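\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,longtable}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\fy}{\varphi}
\newcommand{\lec}{\lesssim}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
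\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]

\title[Breathers for NLS in 3D]{Breathers near the ground state and the failure of\\ soliton resolution for NLS equations in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct breathers for translation invariant nonlinear Schr\"odinger equations in three dimensions with smooth local nonlinearity. These are radial, exponentially localized solutions whose modulus is periodic and not constant in time. They never split into solitons and radiation, so soliton resolution is false for these equations. The nonlinearities for which this happens are $C^\infty$-dense among those having a curve of nondegenerate ground states with non-monotone mass. They accumulate at the cubic-quintic and at the saturable nonlinearity, and they include compactly supported perturbations of the focusing cubic one. For every $k$ we also find a $C^k$ nonlinearity with a ground state which is orbitally but not asymptotically stable. The proof cancels the radiation of all harmonics of an internal mode at once. It rests on the fact that a change of the nonlinearity near the peak amplitude acts as a point source, whose strength is an Abel transform of that change. The main difficulty is a multiplicative loss of derivatives at the turning points of the oscillation, which we bring below the critical factor two of the Nash--Moser method.
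\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a smooth real function on $[0,\infty)$ with $f(0)=0$. Under the usual growth conditions, the NLS equation
\EQ{\label{NLS} i\p_tu+\Delta u+f(|u|^2)u=0,\qquad x\in\R^3,}
is locally well-posed in $H^1$, and conserves the energy and the mass $M(u)=\frac12\|u\|_2^2$, see Cazenave~\cite{Caz}. The basic examples are the cubic nonlinearity $f(\rho)=\rho$ and its cubic-quintic and saturable regularizations
\EQ{\label{models} f(\rho)=\rho-\rho^2,\qquad f(\rho)=\frac{\rho}{1+\rho}.}

Solitons are the $H^1$ solutions $e^{i\om t}Q(x)$ and their images under the symmetries. We call $Q$ a ground state if it is bounded, radial and positive, and $\om>0$. Thus
\[ -\Delta Q+\om Q=f(Q^2)Q. \]
The associated linearized operators, which we always restrict to radial functions, are
\[ L_-=-\Delta+\om-f(Q^2),\qquad L_+=L_--2Q^2f'(Q^2). \]
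If $L_+$ is invertible, then $Q$ is called nondegenerate, and it lies on a smooth curve $\om\mapsto Q_\om$. If moreover $L_+$ has exactly one negative eigenvalue, then the sign of $\p_\om M(Q_\om)$ decides orbital stability, see Grillakis, Shatah, Strauss~\cite{GSS}.

For the cubic equation, Nakanishi, Schlag~\cite{NS} classified the radial solutions with energy at most slightly above that of the ground state. They first showed that such a solution scatters, blows up, or is trapped near the ground states. They then showed that every trapped solution splits into a ground state and a free wave. This second step uses that the linearized equation has no internal modes, see Costin, Huang, Schlag~\cite{CHS}. It is an instance of the {\em soliton resolution conjecture}, which predicts that bounded global solutions of \eqref{NLS} decouple into solitons and radiation, see Soffer~\cite{Sof} and Tao~\cite{Tao2}. For large radial data, Tao~\cite{Tao1} and Liu, Soffer~\cite{LS} separated the free wave from a weakly localized remainder. The central remaining question is whether a solution which stays localized has to be a soliton.

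The expected reason for a positive answer is that any other localized motion generates harmonics in the continuous spectrum, which carry away energy. This mechanism was developed by Sigal~\cite{Sig}, Buslaev, Perelman~\cite{BP}, Soffer, Weinstein~\cite{SW}, and Cuccagna~\cite{Cuc}, under the hypothesis that a certain Fermi golden rule constant is nonzero. If that constant vanishes, infinitely many further harmonics remain available to radiate.

We show here that all of them can be silent at the same time.

\begin{defn}\label{def:br}
A {\em breather} is a solution $u(t,x)=e^{i\om t}U(\Om t,x)$ of \eqref{NLS} with $\Om>0$, where $U$ is smooth, radial in $x$ and $2\pi$-periodic in $t$, decays exponentially in $x$ together with all derivatives, and $|U(t,0)|$ is not constant.
\end{defn}

A breather does not converge in $L^2_{\mathrm{loc}}$ to zero, or to the data of a soliton, along {\em any} sequence of times. Indeed, such a limit equals $e^{i\theta}u(t_*)$ for some $\theta,t_*$. By uniqueness of bounded $H^1$ solutions, $u$ would then be a soliton. It would be at rest by periodicity, and so $|u(t,0)|$ would be constant. Since free waves tend to zero locally, a breather violates soliton resolution even in its sequential form.

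\begin{thm}\label{thm:main}
Suppose that \eqref{NLS} has a curve $\om\mapsto Q_\om$ of nondegenerate ground states along which $\p_\om M(Q_\om)$ takes both signs. Then for any $k\ge1$ and $\de>0$ there exists $g\in C_c^\infty([0,\infty))$ with $g(0)=0$ and $\|g\|_{C^k}<\de$ such that the equation with nonlinearity $f+g$ has a breather. This breather stays for all time within $H^1$-distance $\de$ of one of the orbits $\{e^{i\theta}Q_\om\mid\theta\in\R\}$.
\end{thm}

Both nonlinearities in \eqref{models} satisfy the hypothesis. For the first, Killip, Oh, Pocovnicu, Vi\c{s}an~\cite[Theorem 2.2]{KOPV} proved that the ground states form a nondegenerate curve over $0<\om<3/16$, with mass tending to infinity at both ends. The second is treated in Appendix~\ref{app:sat}. In that case $f+g$ is bounded, and all $H^1$ solutions are global and bounded. Thus no proof of soliton resolution for these models can be stable under $C^\infty$-small perturbations.

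The counterexample can also be made to agree with the equation of~\cite{NS} at small and at large amplitudes.

\begin{thm}\label{thm:cubic}
There exists $g\in C_c^\infty((0,\infty))$ such that
\[ i\p_tu+\Delta u+|u|^2u+g(|u|^2)u=0 \]
has a breather in $\R^3$.
\end{thm}

By scaling, $g$ can be taken uniformly small and supported in an arbitrarily short interval. Our last result shows that the passage from trapping to scattering, which holds in~\cite{NS}, can fail in every neighborhood of a ground state.

\begin{thm}\label{thm:as}
For every $k\ge1$ there exist a bounded, strictly increasing $f\in C^k([0,\infty))$ with $f(0)=0$, a ground state $Q$ which is orbitally stable in $H^1_{\mathrm{rad}}$, and breathers $u_j$ of the same equation with
\[ \sup_{t\in\R}\inf_{\theta\in\R}\|u_j(t)-e^{i\theta}Q\|_{H^1}\to0\qquad(j\to\infty). \]
In particular, $Q$ is not asymptotically stable.
\end{thm}

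These theorems do not decide soliton resolution for the unperturbed cubic, cubic-quintic or saturable equation. Nor do they contradict the versions of the conjecture which are restricted to generic data or generic nonlinearities.

The construction starts from an internal mode of small frequency $\Om$, and we impose $U(-t)=\overline{U(t)}$. The harmonic $e^{i(\om-n\Om)t}$ radiates when $n\Om>\om$, which gives one real condition for each such $n$. Together these conditions form one even function of $t$. On the other hand, $|U(t,0)|^2$ sweeps out an interval once in each half period, and the restriction of $g$ to this interval is also one function. We prove that the second function controls the first at all frequencies.

There is a price at the turning points $t=0,\pi$: an even function of class $C^{2j}$ is only a $C^j$ function of $\cos t$. A loss by a factor of two is exactly the point where the Nash--Moser method breaks down, see \L ojasiewicz, Zehnder~\cite{LZ}. We therefore measure regularity in $\cos t$ throughout. Using that a wave of time frequency $n$ crosses the soliton in a time of order $n^{-1/2}$, we reduce this factor to $4/3$.

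Section~\ref{sec:mode} produces the internal mode. Section~\ref{sec:point} solves the linearized equation with a point source and builds an approximate breather. Section~\ref{sec:red} converts a change of the nonlinearity into a point source, and Section~\ref{sec:inv} deduces the right inverse. The theorems are proved in Sections~\ref{sec:main} and~\ref{sec:cor}.

Breathers have a long history. They exist for the integrable cubic NLS on the line, see Satsuma, Yajima~\cite{SY}, and for the logarithmic NLS, whose nonlinearity is singular at zero, see Ferriere~\cite{Fer}. For Klein-Gordon equations there are examples with periodic coefficients by Blank, Chirilus-Bruckner, Lescarret, Schneider~\cite{BCLS}, with point nonlinearities by Komech, Komech~\cite{KK}, and with tails of infinite energy by Scheider~\cite{Sch}. For translation invariant equations on the line, the work of Segur, Kruskal~\cite{SK}, Denzler~\cite{Den}, Birnir, McKean, Weinstein~\cite{BMW}, and Gomide, Guardia, Seara, Zeng~\cite{GGSZ} points in the opposite direction, and ties families of breathers to integrability. We are not aware of an earlier example of a localized breather for \eqref{NLS} with smooth $f$ in dimension larger than one.

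\section{The ground state and its internal modes}\label{sec:mode}

A ground state is smooth, strictly decreasing in $r=|x|$, and $O(e^{-\sqrt\om r})$ together with its derivatives, see~\cite{GNN}. If $\Delta Q(0)$ were zero, then $Q$ would be constant by ODE uniqueness. Hence
\EQ{\label{peak} Q^2=\rho_0-br^2+O(r^4),\qquad b>0,\qquad f(\rho_0)>\om.}
Moreover $L_-\ge0$, with kernel spanned by $Q$. The function $e^{i\om t}(Q+A\cos\la t+iB\sin\la t)$, with $A,B$ real and radial, solves \eqref{NLS} to first order iff
\EQ{\label{AB} L_+A=-\la B,\qquad L_-B=-\la A.}
In terms of $p_\pm=r(A\pm B)/2$, $W=Q^2f'(Q^2)$ and $V=f(Q^2)+W$, this reads
\EQ{\label{chan} -p_\pm''+(\om\pm\la)p_\pm=Vp_\pm+Wp_\mp\qquad(r>0).}

\begin{defn}\label{def:adm}
We call $\la>0$ {\em resonant} if $\la=\om$, or if \eqref{chan} has a nonzero exponentially decaying solution with
\EQ{\label{bc} p_+(0)=p_-(0)=0\ \text{ if }\la<\om,\qquad p_+(0)=p_-(0)\ \text{ if }\la>\om.}
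A nondegenerate ground state is {\em admissible of order $N$} if there is $\Om_0\in(0,\om/N)$ such that
\begin{enumerate}
\item[(a)] for $\la=\Om_0$, the radial $H^2$ solutions of \eqref{AB} form a line, spanned by $(A,B)$;
\item[(b)] $n\Om_0$ is not resonant for any integer $n\ge2$;
\item[(c)] $A(0)\ne0$.
\end{enumerate}
\end{defn}

For $\la>\om$, condition \eqref{bc} allows $A$, but not $B$, to have a $1/r$ singularity. In case (a) we have $A\neq0$, so $B$ is not a multiple of $Q$, and
\EQ{\label{krein} \LR{A,B}=-\LR{L_-B,B}/\Om_0\ne0.}

Resonance can be expressed by compact operators. Let $\ka_0=\sqrt\om/2$. For continuous $F_\pm=O(e^{-\ka_0r})$, let $p_\pm$ be the decaying solution of $-p_\pm''+(\om\pm\la)p_\pm=F_\pm$ subject to \eqref{bc}, and put $T(\la)F=(Vp_\pm+Wp_\mp)_\pm$. Explicitly,
\EQ{\label{green} p_-(r)=\begin{cases}\displaystyle\int_0^\infty e^{-\xi\max(r,r')}\frac{\sinh(\xi\min(r,r'))}{\xi}F_-(r')\,dr' &(\la=\om-\xi^2),\\[2mm]
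\displaystyle-\int_r^\infty\frac{\sin(\xi(r'-r))}{\xi}F_-(r')\,dr' &(\la=\om+\xi^2).\end{cases}}
Since $V,W=O(e^{-4\ka_0r})$, the operator $T(\la)$ is compact in the weighted supremum norm, and $\la\ne\om$ is resonant iff $1-T(\la)$ is not invertible. In the first case $T$ is analytic in $\xi$ across $\xi=0$. In the second case it is analytic in $\la$ across $\la=\om$, and $\|T(\la)\|\lec\la^{-1/2}$.

\begin{lem}\label{lem:open}
A nondegenerate ground state persists, continuously in $H^2$, under small changes of $\om$ and $C^1_{\mathrm{loc}}$-small changes of $f$ which keep $f(0)=0$. Conditions {\rm(a)} and {\rm(b)} persist, and so does {\rm(c)}.
\end{lem}
\begin{proof}
The implicit function theorem gives a nearby solution. It is positive, because by spectral continuity it is the lowest eigenfunction of the new $L_-$. By \eqref{krein}, the same theorem continues $(\Om_0,A,B)$. The new potentials have uniform exponential bounds, so $T(\la)$ varies continuously. Since $T(\la)$ is uniformly small for large $\la$, only finitely many $n$ matter in (b).
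\end{proof}

An internal mode emerges from zero at an extremum of the mass, cf.~Comech, Pelinovsky~\cite{CP}. We need in addition that its harmonics are not resonant.

\begin{lem}\label{lem:slow}
Under the hypothesis of Theorem~\ref{thm:main}, let $f$ be real analytic on a neighborhood of the range of the $Q_\om^2$. For every $N$ there is an open interval of $\om$ on which $\p_\om M(Q_\om)>0$, and on which {\rm(a)} and {\rm(b)} hold with $\Om_0<\om/N$, apart from countably many $\om$.
\end{lem}
\begin{proof}
By the implicit function theorem, $Q_\om$ is analytic in $\om$, also in exponentially weighted norms. So $M'=\p_\om M(Q_\om)$ changes sign at an isolated zero $\om_0$. For $\la\ne0$, \eqref{AB} is equivalent to $(L_--\la^2L_+^{-1})B=0$. For small $z$ the self-adjoint operator $L_--zL_+^{-1}$ has a single, simple spectral point near zero, of the form $z\,e(z,\om)$ with $e$ analytic. Since $L_+^{-1}Q=-\p_\om Q$, first and second order perturbation theory give
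\[ e(0,\om)=\frac{M'(\om)}{\|Q\|_2^2},\qquad \p_ze(0,\om_0)=-\frac{\LR{L_-^{-1}\p_\om Q,\p_\om Q}}{\|Q\|_2^2}<0. \]
Thus $e$ has a unique small zero $z(\om)$, which is analytic and has the sign of $M'$. On the side of $\om_0$ where $M'>0$, put $\Om_0(\om)=\sqrt{z(\om)}$. Then (a) holds, and $\Om_0(\om)\to0$ as $\om\to\om_0$. For some fixed $c>0$ there is no other resonant value in $(0,2c)$, and there is none at all if $\om=\om_0$.

Both analytic families $1-T$ are therefore invertible somewhere on the line $\om=\om_0$. By the analytic Fredholm theorem, their singular sets meet this line in discrete sets, and are locally the zero sets of analytic functions of $(\xi,\om)$ or $(\la,\om)$. The resonant values are uniformly bounded. So Weierstrass preparation and Puiseux's theorem show that, on a one-sided neighborhood of $\om_0$, the resonant values $\la\ge c$ lie on finitely many analytic graphs $\la=\la_j(\om)\ge c/2$. Each $\la_j/\Om_0$ is analytic and unbounded, so it is an integer for only countably many $\om$.
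\end{proof}

\begin{lem}\label{lem:A0}
If {\rm(a)} and {\rm(b)} hold, then {\rm(c)} can be achieved by a $C^\infty$-small change of $f$ supported in a given neighborhood of $\rho_0$.
\end{lem}
\begin{proof}
Suppose $A(0)=0$. Then $B(0)\ne0$ by ODE uniqueness, and $A=\Om_0B(0)r^2/6+O(r^4)$. Fix $0\le\eta\in C_c^\infty(\R)$ with $\eta(0)>0$, and let $\eta_\de(\rho)=\eta((\rho-\rho_0)/\de)$. Replace $f$ by $f+s\eta_\de$, and denote by a dot the derivative at $s=0$, normalized by $(\dot A,\dot B)\perp(A,B)$.

The function $\eta_\de(Q^2)$ is supported in $r\lec\sqrt\de$, and $L_+^{-1}$ maps $L^1$ to $L^2$. Hence $L_+\dot Q=\eta_\de(Q^2)Q$ gives $\|\dot Q\|_2\lec\de^{3/2}$. Next,
\begin{align*}
L_+\dot A+\Om_0\dot B+\dot\Om_0B&=[\eta_\de(Q^2)+2Q^2\eta_\de'(Q^2)]A+O(|\dot Q|),\\
L_-\dot B+\Om_0\dot A+\dot\Om_0A&=\eta_\de(Q^2)B+O(|\dot Q|).
\end{align*}
The right-hand sides are $O(\de^{3/2})$ in $L^1+L^2\subset H^{-2}$. By (a) and \eqref{krein}, $|\dot\Om_0|+\|\dot A\|_2+\|\dot B\|_2\lec\de^{3/2}$. Applying $(-\Delta+\om)^{-1}$ to the first equation, we obtain
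\begin{align*}
\dot A(0)&=\int_0^\infty2Q^2\eta_\de'(Q^2)A\,r\,dr+O(\de^{3/2})\\
&=\frac{\rho_0\Om_0B(0)}{6b^2}\,\de\int_{-\infty}^0\eta+O(\de^{3/2}).
\end{align*}
This is nonzero for small $\de$. Fix such a $\de$, take $s\ne0$ small, and use Lemma~\ref{lem:open}.
\end{proof}

All three theorems will follow from the next statement, whose proof occupies Sections~\ref{sec:point}--\ref{sec:main}.

\begin{prop}\label{prop:main}
For every $k$ there is $N=N(k)$ with the following property. Let $Q$ be admissible of order $N$ for a smooth $f$, and let $0<\de<\rho_0$. Then there exists $g\in C_c^\infty((\rho_0-\de,\rho_0+\de))$ with $\|g\|_{C^k}<\de$ such that $f+g$ has a breather with $\sup_t\|U(t)-Q\|_{H^1\cap L^\infty}<\de$.
\end{prop}

\section{Point sources and the approximate breather}\label{sec:point}

Fix $f,Q,N,\de$ as in Proposition~\ref{prop:main}; implicit constants may depend on them. Normalize $2Q(0)A(0)=1$. Fix $\ka\in(0,\ka_0)$ such that $\ka^2<\om-n\Om_0$ whenever $n\Om_0<\om$. From now on $t\in\R/2\pi\mathbb Z$, and we have to solve
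\EQ{\label{per} i\Om U_t+\Delta U-\om U+(f+g)(|U|^2)U=0.}

\subsection{Function spaces}
We call $U$ {\em reversible} if $U(-t)=\overline{U(t)}$. By Whitney's theorem on even functions~\cite{Whi}, a smooth radial reversible function has the form
\[ U=U^{(1)}(\tau,\sigma)+i\sin t\;U^{(2)}(\tau,\sigma),\qquad\tau=\cos t,\quad\sigma=\sqrt{1+r^2}, \]
with real smooth components on $[-1,1]\times[1,\infty)$. Derivatives in $\tau$, and bounds on them, always refer to these components. Let $\|U\|_j$ be the sum of the $C^j_b$ norms of $\sigma e^{\ka\sigma}U^{(1)}$ and $\sigma e^{\ka\sigma}U^{(2)}$. From here on, $L^2$ norms are written $\|\cdot\|_{L^2}$.

The class is closed under products and conjugation. On the components, $i\p_t$ is a first order operator in $\tau$, and $\Delta$ is a second order operator in $\sigma$, both with $C_b^\infty$ coefficients. Seeley's extension operator~\cite{See}, which is bounded on $L^2$ and on every $C^j_b$, followed by a smooth frequency cut-off, gives operators $S_\La$, $\La\ge1$, with
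\EQ{\label{smooth} \|S_\La U\|_{j+i}\lec\La^i\|U\|_j,\qquad\|U-S_\La U\|_j\lec\La^{-i}\|U\|_{j+i}.}
In particular, the norms obey the usual interpolation inequalities. For radial $w$ which is regular at the origin we have
\EQ{\label{ell} \frac{\p w}{\p(r^2)}=\frac12\int_0^1(\Delta w)(sr)s^2\,ds.}
Hence the weighted $\sigma$-derivatives of $w$ of order $l+1$ are bounded by $w$ and by those of $\Delta w$ of order $\le l$. For $r\ge1$ this follows from $(rw)_{rr}=r\Delta w$.

\subsection{The point source problem}
We work with $v=rw$ on the half-line. A boundary value $v(t,0)\ne0$ corresponds to a point source for $w$ at the origin. Put
\[ P=i\Om\p_t+\p_r^2-\om,\qquad\|v\|_\X=\sup_{r>0}e^{\ka r}\|v(\cdot,r)\|_{L^2_t}. \]
All estimates are uniform for $\Om$ close to $\Om_0$.

\begin{lem}\label{lem:free}
Let $n_0$ be large, and consider functions with harmonics $e^{int}$, $|n|\ge n_0$, only. Given $F$ and $\eta$, there is a unique pair $(v,h)$, with $h(t)$ real and each harmonic of $v$ being $O(e^{-\ka r})$, such that $Pv=F$ and $v(t,0)=h+\eta$. Uniformly in $n_0$,
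\EQ{\label{freeest} \|v\|_\X+\|h\|_{L^2}\lec\||\p_t|^{-1/2}F\|_\X+\|\eta\|_{L^2}.}
\end{lem}
\begin{proof}
The harmonics solve $v_n''-(\om+n\Om)v_n=F_n$. For $n<0$ the only decaying solution is given by the second kernel in \eqref{green}, which is $O(|n|^{-1/2})$ and supported in $r'>r$. This determines $h_n=v_n(0)-\eta_n$ for $n<0$, and hence for all $n$, since $h$ is real. For $n>0$ we then solve a Dirichlet problem. Its Green function is $O(n^{-1/2}e^{-(\ka+1)|r-r'|})$, and its Poisson kernel is at most $e^{-\ka r}$. Plancherel's and Minkowski's inequalities give \eqref{freeest}.
\end{proof}

Let $\V_0v=Vv+W\bar v$, $U_1=A\cos t+iB\sin t$, and $\Theta_0=i\p_tU_1$.

\begin{lem}\label{lem:point}
There is a linear map which assigns to reversible $F\in\X$ and $\eta\in L^2$ a reversible $v$, a real even $h$, and $c\in\R$, such that
\begin{gather*}
Pv+\V_0v+c\,r\Theta_0=F,\qquad v(t,0)=h+\eta,\\
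\|v\|_\X+\|h\|_{L^2}+|c|\lec\|F\|_\X+\|\eta\|_{L^2}.
\end{gather*}
The pairs of harmonics $\pm n$ decouple, and $h$ contains only those with $|n|\Om_0>\om$.
\end{lem}
\begin{proof}
For $v=p_+e^{int}+p_-e^{-int}$ with real $p_\pm$, the equation is the inhomogeneous form of \eqref{chan} with $\la=n\Om$. All $n\ge n_0$ are treated together by Lemma~\ref{lem:free} and a Neumann series. For the finitely many remaining $n$ it suffices to consider $\Om=\Om_0$.

If $n\Om_0>\om$, then the coefficient of $h$ is free, and the boundary condition prescribes only $p_+(0)-p_-(0)$. If $n\Om_0<\om$, we set that coefficient to zero and obtain a Dirichlet problem. The Fredholm alternative gives solvability for $n\ge2$ by (b), and for $n=0$ by nondegeneracy. For $n=1$ the problem is self-adjoint, with cokernel spanned by $rU_1$. The pairing of $\Theta_0=-B\cos t-iA\sin t$ with $U_1$ is a nonzero multiple of \eqref{krein}, so $c$ removes this obstruction.
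\end{proof}

\subsection{The approximate breather}
For small $a>0$ let
\[ U_a=Q+\sum_{j=1}^Na^jU_j,\qquad\Om_a=\Om_0+\sum_{j=1}^{N-1}a^j\Om_j. \]
Insert these into \eqref{per} with $g=0$. At order $a^j$, $2\le j\le N$, we obtain the equation of Lemma~\ref{lem:point} at $\Om=\Om_0$ for $v=rU_j$ and $c=\Om_{j-1}$, with $\eta=0$. Its right-hand side is determined by the previous orders and has harmonics $|n|\le j$. Since $N\Om_0<\om$, we get $h=0$. So $U_j$ is regular at the origin, and all its norms are finite by \eqref{ell}.

Fix $\chi\in C_c^\infty((\rho_0-\de,\rho_0+\de))$ equal to one near $\rho_0$. We look for $g=\chi\gamma$ with real $\gamma\in C_b^\infty(\R)$, and set
\[ \bu=(U-U_a,\Om-\Om_a,\gamma),\qquad\|\bu\|_j=\|U-U_a\|_j+|\Om-\Om_a|+\|\gamma\|_{C^j_b}. \]
Let $\F(\bu)$ be the left-hand side of \eqref{per}. By construction,
\EQ{\label{res0} \|\F(0)\|_0\lec a^{N+1}.}

\section{Reduction to a point source}\label{sec:red}

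In this section and the next we assume that $a$ is small, and that
\EQ{\label{env} \La\ge a^{-20},\qquad\|\bu\|_{10}\le a^2,\qquad\|\bu\|_{10+j}\lec_ja^2\La^j\quad(j\ge1).}
All constants are independent of $a$ and $\La$. We write $y=O_\La(K)$ if the derivatives of $y$ of each order $j$, in $\tau$ and in the variable $Z$ or $z$ introduced below, are $\lec_jK\La^j$. The linearization of \eqref{per} in $U$ is
\begin{gather*}
\LL=i\Om\p_t+\Delta-\om+\V,\\
\V w=(f+g)(|U|^2)w+2(f+g)'(|U|^2)\,U\Re(\bar Uw).
\end{gather*}
Thus $r\LL w=(P+\V)(rw)$ for $r>0$, and $\V=\V_0+O(a)$.

We magnify the peak of $|U|^2$ by setting
\[ \fy(\tau,Z)=a^{-1}\big(|U|^2\big|_{r^2=aZ}-\rho_0\big),\qquad\fy_0(\tau)=\fy(\tau,0). \]
By \eqref{peak} and the monotonicity of $Q$, there is a fixed $Z_0$ with $\fy\le-7$ for $Z\ge Z_0$. On $0\le Z\le Z_0$,
\EQ{\label{phi} \fy=\tau-bZ+O(a)\ \text{ in }C^{10},\qquad\fy_\tau,\ \fy_Z=O_\La(1).}

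Let $I^\nu H(s)=\Gamma(\nu)^{-1}\int_0^\infty H(s-z)z^{\nu-1}dz$ be the Riemann--Liouville integral, and $I^0H=H$. For real $H\in C_c^\infty((-3,3))$ put
\[ G=I^{1/2}H'',\qquad G_j=I^jG,\qquad\text{so that}\quad H=I^{3/2}G. \]
Changing $g(\rho)$ by $a^{-3/2}G((\rho-\rho_0)/a)$ adds to \eqref{per} the term
\[ \Sigma[H]=a^{-3/2}G\big(\fy(\tau,r^2/a)\big)U. \]
We shall shrink this source to the origin. For $K=K(\theta,t,Z)$ supported in $Z\le Z_0$, and $0<\theta\le a$, define
\begin{gather*}
K^\theta(t,x)=\theta^{-3/2}K(\theta,t,r^2/\theta),\\
\A K=\frac r4\int_0^aK^\theta\,d\theta=\frac14\int_{r^2/a}^\infty K(r^2/Z,t,Z)\frac{dZ}{\sqrt Z}.
\end{gather*}
The function $\A K$ vanishes for $r^2\ge aZ_0$, and $|\p_\tau^i\A K|\lec\sup|\p_\tau^iK|$.

\begin{lem}\label{lem:red}
There are reversible $k_j=O_\La(\La^{j-1})$ and $e_j=O_\La(\La^j)$, $j\ge1$, depending on $(\theta,t,Z)$ but not on $H$, such that for each $J\ge3$ the functions
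\EQ{\label{vE} v_J[H]&=\sum_{j=1}^J\A\big(k_jG_j(\fy)\big),\\
E_J[H]&=r\big(\p_Zk_J\,G_J(\fy)\big)^a-\A\big(e_JG_J(\fy)\big)}
satisfy
\EQ{\label{red} r\Sigma[H]=(P+\V)v_J[H]+E_J[H]\qquad(r>0).}
The boundary value $q_J[H]=v_J[H]|_{r=0}$ has the form
\EQ{\label{q} q_J[H]=\sum_{l=0}^{J-1}\al_l\,(I^lH)(\fy_0)+\int_0^5R_J(t,z)\,G_J(\fy_0-z)\,dz,}
with reversible $\al_l=O_\La(\La^l)$ and $|\p_\tau^iR_J|\lec\La^{J+i}$. The coefficient $\al_0$ does not depend on $J$, and $\al_0=\al_*+O(a)$ in $C^2$ for a constant $\al_*>0$. Finally,
\EQ{\label{small} |E_3[H]|+|q_3[H]-\al_0H(\fy_0)|\lec a\|H\|_{L^2}.}
The constants in these last two estimates do not depend on those in \eqref{env}.
\end{lem}
\begin{proof}
Let $\D_\theta=i\Om\p_t-\om+\V|_{r^2=\theta Z}$. Direct computation gives
\begin{align*}
\LL K^\theta&=\big(\theta^{-1}(4ZK_{ZZ}+6K_Z)+\D_\theta K\big)^\theta,\\
\p_\theta\big[(-K_Z)^\theta\big]&=\big(\theta^{-1}(ZK_{ZZ}+\tfrac32K_Z)-K_{Z\theta}\big)^\theta.
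\end{align*}
For fixed $r>0$, $(K_Z)^\theta$ vanishes when $\theta$ is small. Integrating in $\theta$, we find
\EQ{\label{homot} r(-K_Z)^a=(P+\V)\A K-\A(4K_{Z\theta}+\D_\theta K).}
We solve $4K_{Z\theta}+\D_\theta K=0$ approximately by a progressing wave expansion, cf.~Ludwig~\cite{Lud}. Let $K=\sum_{j=1}^Jk_jG_j(\fy)$, where $k_0=0$ and
\EQ{\label{transport} &4\fy_Z\p_\theta k_j+i\Om\fy_tk_j=-e_{j-1},\qquad e_j:=4\p_Z\p_\theta k_j+\D_\theta k_j,\\
&\fy_Zk_1=-U|_{r^2=aZ},\quad\fy_Zk_j=-\p_Zk_{j-1}\ \ (j\ge2)\qquad\text{at }\theta=a.}
Since $G_j'=G_{j-1}$ is real, the sums telescope:
\[ 4K_{Z\theta}+\D_\theta K=e_JG_J(\fy),\qquad-K_Z|_{\theta=a}=UG(\fy)-\p_Zk_J\,G_J(\fy). \]
So \eqref{homot} is \eqref{red}. As $i\fy_t=-i\sin t\,\fy_\tau$, \eqref{transport} is a linear ODE in $\theta$ for the two components of $k_j$, with coefficients $O_\La(1)$. Each step of the recursion uses one derivative in $(\tau,Z)$. Hence $k_j,\p_\theta k_j=O_\La(\La^{j-1})$ by induction, and $e_j=O_\La(\La^j)$.

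To compute the boundary value, substitute $z=\fy_0(\tau)-\fy(\tau,Z)$. By \eqref{phi},
\[ q_J[H]=\sum_{j=1}^J\int_0^5\tilde k_j(t,z)\,G_j(\fy_0-z)\frac{dz}{\sqrt z},\qquad\tilde k_j=\frac{k_j|_{\theta=0}}{4|\fy_Z|}\sqrt{\frac zZ}, \]
and $\tilde k_j=O_\La(\La^{j-1})$. Expand $\tilde k_j$ at $z=0$ up to degree $J-j$. The term $z^l$ contributes a multiple of $I^{l+1/2}G_j=I^{j+l-1}H$, with a coefficient $O_\La(\La^{j+l-1})$. The $i$-th $z$-derivative of the Taylor remainder is $O(\La^Jz^{J-j+1-i})$ for $i\le J-j$, and each $\tau$-derivative costs a further $\La$. Integrating by parts $J-j$ times in the remainder gives \eqref{q}, with $\al_0=\sqrt\pi\,\tilde k_1(t,0)$.

For $j\le3$, the bound $\|\bu\|_{10}\le a^2$ controls $k_j$ and $\p_\theta k_j$ in $C^7$. The functions $U$, $\V$, $\fy_Z=\p|U|^2/\p(r^2)$ and $\fy_\tau=a^{-1}\p_\tau|U|^2$ are bounded in $C^9$ with respect to $(\tau,r^2)$, and they are evaluated at $r^2=aZ$ or $\theta Z$. So every $Z$-derivative gains a factor $a$. At $\theta=a$ this gives $k_j=O(a^{j-1})$ and $\p_Zk_3=O(a^3)$. The $\theta$-interval has length $a$, and therefore
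\[ k_1=Q(0)/b+O(a),\qquad k_2,\ k_3,\ e_3=O(a)\qquad\text{in }C^5. \]
Thus $\tilde k_1-Q(0)/(4b^{3/2})$, $\tilde k_2$ and $\tilde k_3$ are $O(a)$ in $C^5$. Since $IH$, $I^2H$ and $G_3=I^{3/2}H$ are locally bounded by $\|H\|_{L^2}$, the last two assertions follow.
\end{proof}

The expressions for $E_J$, $q_J$ and $v_J-v_3$ make sense for $H\in L^2$ supported in $(-3,3)$. By density, we then still have
\EQ{\label{diff} (P+\V)(v_J-v_3)=E_3-E_J,\qquad(v_J-v_3)|_{r=0}=q_J-q_3.}

\section{The right inverse}\label{sec:inv}

\begin{prop}\label{prop:inv}
There is an absolute constant $C_0$ with the following property. Assume \eqref{env} with $a$ small. Let $S$ be radial and reversible, with $\|S\|_j\lec_j\e\La^j$ for all $j$. Then $\F'(\bu)\bw=S$ has a solution with
\[ \|\bw\|_j\lec_j\e\La^{7j/5+C_0}\qquad(j\ge0). \]
The constants depend only on the fixed data and on the constants in the hypotheses.
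\end{prop}

The proof takes up this section. In exponents, $C$ denotes absolute constants, independent of the order of differentiation. Let $\Theta=iU_t/a$. Then $\|\Theta-\Theta_0\|_0\lec a$ and $\|\Theta\|_j\lec\La^j$.

\subsection{Solution in $L^2$}
Given a real even $h\in L^2$, define $H$ on $\fy_0([-1,1])$ by $H(\fy_0(\cos t))=h(t)$. Extend it by Seeley's operator and a cut-off to a function supported in $[-2,2]$. Then $\|H\|_{L^2}\lec\|h\|_{L^2}$. Consider
\EQ{\label{reduced} (P+\V)v+c\,r\Theta+E_3[H]=rS,\qquad v(t,0)=q_3[H].}
By Lemma~\ref{lem:red}, this is an $O(a)$ perturbation of the problem in Lemma~\ref{lem:point}, with $\al_*h$ in place of $h$. A Neumann series gives a solution with
\EQ{\label{L2} \|v\|_\X+\|h\|_{L^2}+\|H\|_{L^2}+|c|\lec\e.}

\subsection{Regularity in time}
Fix $m\ge1$ and let $J=m+3$. Split $H=H^\flat+H^\sharp$, where $H^\flat$ is the mollification of $H$ at scale $1/\La$ by a real $C_c^\infty$ kernel whose moments of orders $1,\dots,J$ vanish. For $l\le J$, the map $H\mapsto I^lH^\sharp$ is convolution with a compactly supported measure of mass $O(\La^{-l})$. So on bounded sets
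\EQ{\label{hi} |I^lH^\sharp|\lec\e\La^{1-l}\ \ (1\le l\le J),\qquad|G_j[H^\sharp]|\lec\e\La^{3-j}\ \ (3\le j\le J),}
while $|\p^iH^\flat|\lec\e\La^{i+1}$. Put
\[ \tilde v=v+(v_J-v_3)[H^\sharp],\qquad y_l=\La^l(I^lH^\sharp)(\fy_0). \]
By \eqref{diff} and \eqref{q},
\EQ{\label{tv} (P+\V)\tilde v=\tilde F,\qquad\tilde v(t,0)=\al_0y_0+\sum_{l=1}^{J-1}\La^{-l}\al_ly_l+\tilde q.}
Here $\tilde F=rS-c\,r\Theta-E_3[H^\flat]-E_J[H^\sharp]$, and $\tilde q$ is the sum of $q_3[H^\flat]$ and the integral term of $q_J[H^\sharp]$. Lemma~\ref{lem:red}, \eqref{hi} and $a^{-1}\le\La$ give
\EQ{\label{data} &e^{\ka r}|\p_\tau^i\tilde F|+|\p_\tau^i\tilde q|\lec\e\La^{i+C}\quad(i\le m),\\
&\|\tilde v\|_\X+\sum_{l=0}^{J-1}\|y_l\|_{L^2}\lec\e\La^C.}

Near the turning points these data oscillate more slowly in $t$ than in $\tau$. To exploit this we introduce the local frequency
\[ \mu(t)=\La\big(\sin^2t+\La^{-2/3}\big)^{1/2},\qquad\mu\ge\La^{2/3},\quad|\p_t^i\mu|\lec\La^{i/3}\mu. \]
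By the chain rule and $\La\le\mu^2$, bounds $|\p_\tau^iy|\lec\La^i$ for $i\le m$ imply $|\p_t^iy|\lec\mu^i$ for $i\le m$. Let
\[ \tilde v^{\,i}=\mu^{-i}\p_t^i\tilde v,\qquad y^i=\mu^{-i}\p_t^iy_0,\qquad X_i=\|\tilde v^{\,i}\|_\X+\|y^i\|_{L^2}. \]
We claim that
\EQ{\label{X} X_i\lec\e\La^C\qquad(0\le i\le m).}
Note first that for $l\ge1$,
\EQ{\label{yl} \p_ty_l=-\La\sin t\,\fy_0'\,y_{l-1},\qquad|\p_t^i(\La\sin t\,\fy_0')|\lec\mu^{i+1}.}
In particular, each $y_l$ with $l\ge1$ is one derivative smoother than $y_0$. Lemma~\ref{lem:free}, applied to fractional time derivatives of $\tilde v/\al_0$, thus gains half a derivative for $\tilde v$ and $y_0$ at each step, up to order $m$. So the $X_i$ are finite.

Suppose \eqref{X} is known below some $i\ge1$. We apply \eqref{freeest} to the high harmonics of $\psi=\tilde v^{\,i}/\al_0$, with $y^i$ as the real part $h$ of the boundary data. The finitely many low harmonics of $\psi$ and $y^i$ are $O(X_{i-1})$, by one integration by parts. By \eqref{tv}--\eqref{yl} and the Leibniz rule,
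\[ \psi(t,0)=y^i+O_{L^2}(\e\La^C),\qquad P\psi=\beta\tilde v^{\,i}+O_\X(\e\La^C), \]
where $\beta=-\al_0^{-1}\big(\V+i\Om\,\p_t\log(\mu^i\al_0)\big)$ is a real-linear multiplier with $|\beta|\lec\La^{1/3}$ and $|\p_t\beta|\lec\mu$. For $\zeta=\beta\mu^{-1}\tilde v^{\,i-1}$ we have
\[ \beta\tilde v^{\,i}=\p_t\zeta+O_\X(X_{i-1}),\qquad\|\zeta\|_\X\lec\La^{-1/3}X_{i-1}. \]
Hence $\|\p_t\zeta\|_\X\lec\La^{1/3}X_i+X_{i-1}$, and by interpolation
\[ \||\p_t|^{1/2}\zeta\|_\X\lec(X_iX_{i-1})^{1/2}+X_{i-1}. \]
So \eqref{freeest} gives $X_i\lec(X_iX_{i-1})^{1/2}+\e\La^C$, with the same exponent $C$. This proves \eqref{X}.

\subsection{The turning points}
Let $y$ be a reversible function with $\|\mu^{-i}\p_t^iy\|_{L^2}\le1$ for $i\le2j+2$. We show that
\EQ{\label{43} |\p_\tau^jy|\lec\La^{4j/3+C}.}
By Sobolev's inequality, $|\p_t^iy|\lec\La^{1/2}\mu^i$ for $i\le2j+1$. Where $|\sin t|\ge\La^{-1/3}$ we have $\mu\lec\La|\sin t|$, so each $\p_\tau=-(\sin t)^{-1}\p_t$ costs at most $\La$. On the interval $|t|\lec\La^{-1/3}$ we have $\mu\simeq\La^{2/3}$. There we use that an even function $y$ satisfies
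\[ t^{-1}\p_ty(t)=\int_0^1y''(st)\,ds, \]
which is again even. So each $\p_\tau$ costs at most $\La^{4/3}$. Dividing the odd part by $\sin t$ costs one more $t$-derivative. The point $t=\pi$ is treated in the same way, and \eqref{43} follows.

Take $m=2j+2$, and apply \eqref{43} to $y_0$ and to $\tilde v(\cdot,r)$. Since $h=y_0+H^\flat(\fy_0)$, and the extension operator is bounded on $C^j$, we obtain
\EQ{\label{Hreg} \|H\|_{C^j}+e^{\ka r}|\p_\tau^j\tilde v|\lec\e\La^{4j/3+C}.}
The function $H$ does not depend on $m$, so it is smooth.

\subsection{Conclusion of the proof}
Define $w$ by
\[ rw=v-v_3[H]=\tilde v-v_J[H^\sharp]-v_3[H^\flat]. \]
By \eqref{red} and \eqref{reduced}, $rw$ vanishes at $r=0$, and
\EQ{\label{final} \LL w+c\,\Theta+\Sigma[H]=S.}
By \eqref{Hreg} and the moment conditions, $|\p^jG_l[H^\sharp]|\lec\e\La^{4j/3+C-l}$ for $l\le J$. The factor $\La^{-l}$ compensates for the size of $k_l$ in \eqref{vE}. Thus
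\[ e^{\ka r}|\p_\tau^j(rw)|\lec\e\La^{4j/3+C}\qquad(j\ge0). \]

Let $\gamma_1(\rho)=a^{-3/2}G((\rho-\rho_0)/a)$, cut off smoothly between $\rho_0+2a$ and $\rho_0+3a$, which is above the range of $|U|^2$. Then $\chi\gamma_1=\gamma_1$ and $\Sigma[H]=\gamma_1(|U|^2)U$. Since $a^{-1}\La^{4/3}\le\La^{7/5}$,
\[ \|\gamma_1\|_{C^j_b}+\|\Sigma[H]\|_j\lec\e\La^{7j/5+C}. \]
Equation \eqref{final} bounds $\p_r^2\p_\tau^j(rw)$, and hence $\p_\tau^jw$ up to $r=0$. By \eqref{ell} and \eqref{final}, each $\sigma$-derivative of $w$ can be traded for one $\tau$-derivative. Induction on the number of $\sigma$-derivatives gives $\|w\|_j\lec\e\La^{7j/5+C}$. Finally, \eqref{final} says that $\bw=(w,c/a,\gamma_1)$ solves $\F'(\bu)\bw=S$. This proves Proposition~\ref{prop:inv}.\qed

\section{The proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We use a Nash--Moser iteration with multiplicative loss, in the spirit of~\cite{LZ}. Let
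\[ \nu=10(C_0+k+10),\qquad N(k)=\lceil20\nu\rceil,\qquad\La_0=a^{-20},\quad\La_{n+1}=\La_n^{3/2}. \]
The operators $S_\La$ act on $\gamma$ by frequency cut-off, and on $\Om$ as the identity. Starting from $\bu_0=0$, define
\[ \F'(\bu_n)\bw_n=-\F(\bu_n),\qquad\bu_{n+1}=S_{\La_{n+1}}(\bu_n+\bw_n), \]
and let $\e_n=\|\F(\bu_n)\|_0$. We show by induction that, for small $a$, the pair $(\bu_n,\La_n)$ satisfies \eqref{env} with fixed constants, and $\e_n\le\La_n^{-\nu}$. For $n=0$ this is \eqref{res0}.

Assume it up to step $n$. By the chain rule $\|\F(\bu_n)\|_{10j}\lec\La_n^{10j}$, so by interpolation $\|\F(\bu_n)\|_j\lec\e_n^{9/10}\La_n^j$. Proposition~\ref{prop:inv} provides $\bw_n$ with
\EQ{\label{wn} \|\bw_n\|_j\lec_j\e_n^{9/10}\La_n^{7j/5+C_0}.}
In particular $\|\bu_n+\bw_n\|_j\lec\La_n^{7j/5+C_0}$ for all $j$. Since $7/5<3/2$, \eqref{smooth} yields
\EQ{\label{trunc} \|\bu_{n+1}-\bu_n-\bw_n\|_j\lec_{j,L}\La_n^{-L}\qquad\text{for all }j,L.}
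By the choice of $\nu$, both $\bw_n$ and $\bu_{n+1}-\bu_n$ are $O(\La_n^{-1})$ in the norm of order $k+10$. Summing over the steps, we get
\EQ{\label{tot} \|\bu_n+\bw_n\|_{k+10}+\|\bu_{n+1}\|_{k+10}\lec a^{20}.}
Together with \eqref{smooth}, this gives \eqref{env} at step $n+1$. Taylor's formula gives $\|\F(\bu_n+\bw_n)\|_0\lec\|\bw_n\|_1^2$, whence
\EQ{\label{quad} \e_{n+1}\lec_L\e_n^{9/5}\La_n^{2C_0+3}+\La_n^{-L}.}
For every $\nu'\ge\nu$ we have $\frac95\nu'-2C_0-3\ge\frac32(\nu'+1)+1$. So \eqref{quad} shows that
\[ \e_n\le\La_n^{-\nu'}\implies\e_{n+1}\le\La_{n+1}^{-\nu'-1}, \]
once $\La_n$ is large in terms of $\nu'$. With $\nu'=\nu$ this closes the induction.

Applying the same implication for successively larger $\nu'$ and $n$, we see that $\e_n=O(\La_n^{-\nu'})$ for every $\nu'$. By \eqref{wn} and \eqref{trunc}, $\bu_n$ converges in every norm to a zero $\bu$ of $\F$, and $\|\bu\|_{k+10}\lec a^{20}$ by \eqref{tot}. Thus $g=\chi\gamma$ is smooth, and $U$ is a smooth, exponentially decaying solution of \eqref{per}. Moreover
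\[ \|g\|_{C^k}\lec a^{20},\qquad\|U-Q\|_1\lec a,\qquad|U(t,0)|^2=\rho_0+a\cos t+O(a^2). \]
For small $a$ this is the required breather.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Restrict the curve to a compact interval on which $\p_\om M$ takes both signs. By a compactly supported, $C^k$-small change we can make $f$ a polynomial on a neighborhood of $[0,\max_\om Q_\om(0)^2]$, still with $f(0)=0$. The curve persists by Lemma~\ref{lem:open}, and $\p_\om M=-\LR{L_+^{-1}Q_\om,Q_\om}$ still takes both signs. After a further small change, Lemmas~\ref{lem:slow} and~\ref{lem:A0} give a ground state which is admissible of order $N(k)$ and is as close as we like to the original curve. Now apply Proposition~\ref{prop:main}.
\end{proof}

\section{Proof of Theorems \ref{thm:cubic}, \ref{thm:as}}\label{sec:cor}

Apply Lemmas~\ref{lem:slow} and~\ref{lem:A0} to the saturable curve of Lemma~\ref{lem:sat}. Along this curve $Q_\om(0)$ is analytic and tends to zero with $\om$, so $\p_\om Q_\om(0)$ has only isolated zeros. We obtain a smooth, bounded $f_*$ with $f_*'>0$, equal to $\rho/(1+\rho)$ outside a compact subset of $(0,\infty)$. It has a ground state $Q_*$ which is admissible of order $N(k)$, and at which
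\EQ{\label{star} \p_\om M>0,\qquad\p_\om Q(0)\ne0,\qquad L_+\text{ has exactly one negative eigenvalue}.}
Let $\rho_*=Q_*(0)^2$.

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
We have $f_*(\rho)-\rho=O(\rho^2)$. So replacing $f_*$ by $\rho$ near zero, by means of a cut-off at a small scale, is a $C^1$-small change. It preserves admissibility by Lemma~\ref{lem:open}. Replacing $f_*$ by $\rho$ for large $\rho$ does not affect the ground state. Proposition~\ref{prop:main} now gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:as}]
Let $f$ be $C^1$-close to $f_*$ and let $\rho$ be close to $\rho_*$. By \eqref{star} and the implicit function theorem, there is a ground state $Q[f,\rho]$ near $Q_*$ with $Q[f,\rho](0)^2=\rho$, which depends continuously on $(f,\rho)$. It satisfies \eqref{star}, and by Lemma~\ref{lem:open} it is admissible of order $N(k)$.

Choose $\rho_j\uparrow\rho_*$ strictly, all close to $\rho_*$. Choose $\de_j>0$ with small sum, such that the intervals $[\rho_j-\de_j,\rho_j+\de_j]$ are disjoint. Let $f_0=f_*$. Proposition~\ref{prop:main}, applied to $Q[f_{j-1},\rho_j]$, gives $f_j=f_{j-1}+g_j$, where $g_j$ is supported in the $j$-th interval and $\|g_j\|_{C^k}<\de_j$. It also gives a breather $u_j$ for $f_j$ which is $\de_j$-close to the orbit of $Q[f_{j-1},\rho_j]$, and we may require $|u_j|^2<\rho_j+\de_j$.

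The limit $f=\lim f_j$ is bounded, strictly increasing and of class $C^k$. The later corrections vanish on the range of $|u_j|^2$, so every $u_j$ is a breather for $f$. Moreover $Q[f_{j-1},\rho_j]\to Q:=Q[f,\rho_*]$ in $H^1$. Finally, $Q$ is nondegenerate, $L_+$ has one negative eigenvalue, and $\p_\om M>0$. So $Q$ is orbitally stable in $H^1_{\mathrm{rad}}$ by~\cite{GSS}.
\end{proof}

\appendix
\section{Ground states of the saturable equation}\label{app:sat}

We include the following standard argument for completeness. It uses only that, for the cubic ground state, the radial operator $L_+$ has one negative eigenvalue and no kernel, see~\cite[Section 2]{NS}.

\begin{lem}\label{lem:sat}
For $f(\rho)=\rho/(1+\rho)$ there is a curve $Q_\om$, $0<\om<\om_1$, of nondegenerate ground states along which $\p_\om M$ takes both signs. On it $L_+$ has exactly one negative eigenvalue, and $Q_\om(0)\to0$ as $\om\to0$.
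\end{lem}
\begin{proof}
Writing $Q_\om=\sqrt\om\,\tilde Q(\sqrt\om\,x)$ gives $-\Delta\tilde Q+\tilde Q=\tilde Q^3/(1+\om\tilde Q^2)$. So the curve issues from the cubic ground state, and $M(Q_\om)=\om^{-1/2}M(\tilde Q)$ has negative derivative for small $\om$. Let $(0,\om_1)$ be its maximal interval of nondegenerate continuation. By \eqref{peak}, $\om_1\le1$.

Suppose that $\p_\om M\le0$ throughout. Since $f$ is bounded, $Q_\om$ stays bounded in $H^2$ as $\om\to\om_1$. Then \eqref{peak} shows that $\om_1<1$, and that $Q_\om(0)$ stays away from zero. By radial compactness, a subsequence converges in $H^2$ to a ground state $Q$, whose $L_+$ has at most one negative eigenvalue. Also $\LR{L_+Q,Q}<0$.

A nonzero element of the kernel of $L_+$ would therefore be the second eigenfunction, and would change sign at exactly one radius. It would be orthogonal to
\[ L_+Q=-2Q^3f'(Q^2)\quad\text{and}\quad L_+(x\cdot\nabla Q)=-2(\om-f(Q^2))Q. \]
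The quotient of the second function by the first is $\om/Q^2+2\om-1-(1-\om)Q^2$, which is strictly monotone in $r$. So some combination of the two changes sign exactly at that radius, a contradiction. Hence $Q$ is nondegenerate and the curve extends beyond $\om_1$, contrary to maximality.
\end{proof}

\section{Table of Notation}
{\small
\begin{longtable}{l|l|l}
\hline
symbols & meaning & introduced in\\
\hline
$\rho_0$, $b$ & height and curvature of the peak of $Q^2$ & \eqref{peak}\\
$\Om_0$, $(A,B)$, $N$ & internal mode and its order & Definition~\ref{def:adm}\\
$\tau$, $\sigma$, $\|\cdot\|_j$, $\X$ & variables and norms & Section~\ref{sec:point}\\
$a$, $U_a$, $\bu$, $\F$ & amplitude, approximation, unknown, equation & Section~\ref{sec:point}\\
$P$, $\V$, $\LL$ & free, potential and full linearized operators & Sections~\ref{sec:point}, \ref{sec:red}\\
$\fy$, $\fy_0$ & magnified peak of $|U|^2$ & \eqref{phi}\\
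$G$, $H$ & change of nonlinearity, its Abel transform & Section~\ref{sec:red}\\
$v_J$, $q_J$, $E_J$ & corrector, point source, remainder & Lemma~\ref{lem:red}\\
$\La$, $\mu$ & frequency in $\tau$, local frequency in $t$ & \eqref{env}, Section~\ref{sec:inv}\\
\hline
\end{longtable}}

\end{document}
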